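# The dimension of every projection of a self-similar measure

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\nu$ be a self-similar measure on $\mathbb R^d$, with no assumption on separation or on the rotation group $G$. We prove that every linear projection of $\nu$ is exact dimensional. Its dimension is given by a formula involving only countably many subspaces, all invariant under the identity component $G^\circ$. This yields a criterion for dimension preservation that is sharp in every dimension and codimension when $G$ is connected. In particular, all projections preserve dimension as soon as $G^\circ$ acts irreducibly. We also obtain a formula for real-analytic images, and show that Hausdorff and box dimension agree for every projection of a self-similar set.

## 1. Introduction

Let $f_i(x)=r_ih_ix+b_i$ be finitely many similarities of $\mathbb R^d$, with $0<r_i<1$ and $h_i\in O(d)$. Let $K$ be their attractor, and let $\nu=\sum_i p_i\,f_i\nu$ be the self-similar measure with weights $p_i>0$. The *rotation group* $G$ is the closed group generated by the $h_i$. Its identity component is $G^\circ$ and its Haar probability measure is $\lambda$.

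We write $\pi_V:\mathbb R^d\to\mathbb R^d$ for the orthogonal projection onto a subspace $V$. We say that $V$ *preserves dimension* if
$$\dim\pi_V\nu=\min\{\dim V,\dim\nu\}.$$

### Previous results

- Hochman and Shmerkin [HS] proved, under strong separation, that every $k$-plane preserves dimension when $G$ is transitive on $k$-planes. Falconer and Jin [FJ] removed the separation condition. They also proved, for arbitrary $G$, that $\pi_Vg\nu$ is exact dimensional for almost every $g\in G$. For sets, see Farkas [Fa].
- Algom and Shmerkin [AS] proved that $V$ preserves dimension if the orbit $GV$ contains the osculating $k$-planes of a non-degenerate curve. This is sharp for lines and hyperplanes. Their proof uses the restricted projection theorem of Gan, Guo and Wang [GGW].
- Orponen and Shmerkin [OS] and Cohen, Shmerkin, Wang and Zakharov [CSWZ] have since proved restricted projection theorems for families of planes that do not concentrate near Schubert cycles. These enlarge the supply of orbits to which the method of [AS] applies.
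- Wu [Wu], improving Hochman [H1], proved that a planar self-similar measure has at most countably many directions that fail to preserve dimension.

Two questions are raised in [AS].

**(Q1)** Is $\dim\pi_{gV}\nu$ the same for *all* $g\in G$? (Remark 4.2 there.)

**(Q2)** If $G$ is a maximal torus of $SO(4)$, does an open set of 2-planes preserve dimension?

### New results

**Theorem 1.** *For every self-similar measure $\nu$ there is a countable family $\mathcal W$ of $G^\circ$-invariant subspaces, containing $\{0\}$ and $\mathbb R^d$, with the following property. For every subspace $V$, the measure $\pi_V\nu$ is exact dimensional and*
$$\boxed{\ \dim\pi_V\nu=\min_{W\in\mathcal W}\big\{\dim\pi_W\nu+\dim V-\dim(V\cap W)\big\}.\ }\tag{1}$$
*The minimum is unchanged if taken over all $G^\circ$-invariant subspaces. Moreover, $\dim\pi_{gV}\nu=\dim\pi_V\nu$ for all $g\in G$.*

The last assertion answers (Q1). For $G^\circ$-invariant $W$, the measure $\pi_W\nu$ is graph-directed self-similar, possibly with overlaps. We do not compute its dimension. Theorem 1 says that countably many such dimensions determine all the others.

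Call $V$ and $W$ *transversal* if $V\cap W=\{0\}$ or $V+W=\mathbb R^d$.

**Corollary 2.**

1. *If $V$ is transversal to every $W\in\mathcal W$, then $V$ preserves dimension. Hence the exceptional $k$-planes lie in a countable union of proper Schubert varieties.*
2. *If $V$ is transversal to every $G^\circ$-invariant subspace, then $V$ preserves dimension. In particular, if $G^\circ$ acts irreducibly, every subspace preserves dimension.*
3. *Conversely, let $G\le O(d)$ be closed and connected, and let $V$ be non-transversal to some $G$-invariant subspace. Then $V$ fails to preserve dimension for some strongly separated self-similar measure with rotation group $G$.*
4. *If $G\le O(d)$ is closed and $G^\circ$ is reducible, then some strongly separated self-similar measure with rotation group $G$ has a subspace that fails to preserve dimension.*

Part 2 contains the main theorem of [AS]. Indeed, after applying an element of $G$, the osculating planes of their curve $\gamma$ lie in $G^\circ V$. For any proper subspace $W$, the coordinates of $\pi_{W^\perp}\gamma'$ in a basis of $W^\perp$ are linearly independent on every interval. So their Wronskian is nonzero somewhere, and there the osculating plane is transversal to $W$. If $W$ is $G^\circ$-invariant, it follows that $V$ is transversal to $W$.

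A maximal torus of $SO(4)$ has exactly two nontrivial invariant subspaces $E_1,E_2$. So every 2-plane with $V\cap E_1=V\cap E_2=\{0\}$ preserves dimension. This is an open dense set, which answers (Q2).

Part 2 also applies to orbits along which the restricted Marstrand theorem is false. Let $G=SO(3)\times SO(3)$ act on $\mathbb R^3\otimes\mathbb R^3$, and let $V=\mathbb R^3\otimes e_1$. Every $\pi_{gV}$ maps the 3-dimensional set $e_1\otimes\mathbb R^3$ onto a line. But the action is irreducible, so $V$ preserves dimension for every self-similar measure with this rotation group.

The countability of $\mathcal W$ lets us treat nonlinear maps.

**Theorem 3.** *Suppose $K$ lies in no affine hyperplane. Let $\Omega\subset\mathbb R^d$ be open and connected with $\nu(\Omega)=1$, and let $F:\Omega\to\mathbb R^k$ be real-analytic. Then $F\nu$ is exact dimensional and*
$$\dim F\nu=\min_{W\in\mathcal W}\Big\{\dim\pi_W\nu+\max_{x\in\Omega}\operatorname{rank}\big(DF(x)|_{W^\perp}\big)\Big\}.$$

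The hypothesis on $K$ can always be arranged by restricting to its affine span.

**Theorem 4.** *Let $K\subset\mathbb R^d$ be any self-similar set.*

1. *For every $V$, the Hausdorff and box dimensions of $\pi_VK$ coincide.*
2. *There is a countable family of $G^\circ$-invariant subspaces such that $\dim_H\pi_VK=\min\{\dim V,\dim_HK\}$ whenever $V$ is transversal to all of them.*
3. *For every $a\in\mathbb R^d$, $\ \dim_H\{|x-a|:x\in K\}=\min\{1,\dim_HK\}$.*

For earlier results on distance sets of self-similar sets, see [O] (in the plane), [FJ] (dense rotations) and [B] (in $\mathbb R^3$).

### Method and credits

We use no Marstrand-type theorem. The main step, Proposition 8, is a version for projections of Hochman's theorem on entropy at fine scales [H1, H2]. We prove it directly, using averaged entropy and a decomposition into two-point measures, both as in Varjú [V]. The idea of comparing two very close projections at a still finer scale comes from Wu [Wu]. Lemma 7 is a form of the local entropy averages method of [HS, FJ]. Lemma 10 is modelled on the description of a matroid by its cyclic flats.

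We use textbook facts about Shannon entropy and about local, Hausdorff and packing dimensions [F, Chapter 10]. Beyond these we use only the following two results.

**(FJ1)** [FJ, §2] The map $(\omega,g)\mapsto(\sigma\omega,gh_{\omega_1})$, where $\sigma$ is the shift, is ergodic for $p^{\mathbb N}\times\lambda$.

**(FJ2)** [FJ, Theorem 3.1] For each $V$ there is a number $\beta$ such that $\pi_Vg\nu$ is exact dimensional of dimension $\beta$ for $\lambda$-almost every $g$.

These are stated in [FJ] for $h_i\in SO(d)$. The general case follows by using $h_i\oplus\det h_i$ on $\mathbb R^{d+1}$.

## 2. Entropy

Logarithms are to base 2. Implicit constants may depend on the ambient dimension and on the weighted system.

Let $Z$ be a bounded random vector in $\mathbb R^D$ with law $\mu$. For $t\in\mathbb R$ consider the probability density
$$\rho_t^\mu(y)=\mathbb P\big(2^tZ\in y+[0,1)^D\big),$$
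and put
$$H_t(\mu)=H_t(Z)=-\int\rho_t^\mu\log\rho_t^\mu=\int_{[0,1)^D}H\big(\lfloor2^tZ-x\rfloor\big)\,dx.$$
Here $H$ is Shannon entropy.

We have $H_t(2^{-s}Z+b)=H_{t-s}(Z)$. By dominated convergence, $H_t$ is weakly continuous on measures supported in a fixed compact set.

Also $H_t(Z)=H(\lfloor2^tZ\rfloor)+O(1)$, so the usual Shannon inequalities hold for $H_t$ up to $O(1)$. In particular, $H_t$ changes by $O(1)$ under isometries, under bounded changes of $t$, and under perturbations of $Z$ of size $O(2^{-t})$.

For an integer $m\ge1$ put
$$\Delta_{t,m}=H_t-H_{t-m}.$$
This is the average over $x\in[0,2^m)^D$ of the conditional entropy of $\lfloor2^tZ-x\rfloor$ given $\lfloor2^{-m}(2^tZ-x)\rfloor$. Therefore $0\le\Delta_{t,m}\le Dm$, and **both $H_t$ and $\Delta_{t,m}$ are concave in $\mu$, with no error term**. Telescoping gives
$$\sum_{s=n+1}^{2n}\Delta_{s,m}(\mu)=m\big(H_{2n}(\mu)-H_n(\mu)\big)+O(m^2).\tag{2}$$

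Define $\operatorname{tv}_t(\mu,\mu')=\frac12\|\rho_t^\mu-\rho_t^{\mu'}\|_1$. This pseudometric is unchanged when both measures are translated by the same vector. If $\mu$ and $\mu'$ have a coupling with $|Z-Z'|\le\delta$, then
$$\operatorname{tv}_t(\mu,\mu')\le D2^t\delta.\tag{3}$$
We need two more inequalities:
$$H_t\Big(\frac1N\sum_{j=1}^N\mu_j\Big)-\frac1N\sum_{j=1}^NH_t(\mu_j)\le(\log N)\sum_{j<N}\operatorname{tv}_t(\mu_j,\mu_{j+1}),\tag{4}$$
$$H_t\Big(\frac{\mu+\mu'}2\Big)-\frac{H_t(\mu)+H_t(\mu')}2\ge\frac12\operatorname{tv}_t(\mu,\mu')^2.\tag{5}$$

The left side of (4) is the mutual information between a uniform index $j$ and a sample from $\rho_t^{\mu_j}$. The common part $\min_j\rho_t^{\mu_j}$ has mass $1-\kappa$, where $\kappa\le\sum_{j<N}\operatorname{tv}_t(\mu_j,\mu_{j+1})$. Mutual information is convex in the conditional laws, so it is at most $\kappa\log N$.

The left side of (5) is the average relative entropy of the two densities with respect to their mean. So (5) follows from Pinsker's inequality.

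## 3. The averaged dimension

Translate so that $0\in K$. For a word $u=i_1\dots i_n$ write $f_u=f_{i_1}\circ\dots\circ f_{i_n}$, with ratio $r_u$ and orthogonal part $h_u$. Let $\omega$ have law $p^{\mathbb N}$, so that $X=\lim_n f_{\omega|n}(0)$ has law $\nu$.

For real $t\ge0$, let $u_t$ be the shortest prefix of $\omega$ with $r_{u_t}\le2^{-t}$, and put $x_t=f_{u_t}(0)$. Then $r_{u_t}\asymp2^{-t}$ and $|X-x_t|=O(2^{-t})$. Given $u_t$, the law of $X$ is $f_{u_t}\nu$.

**Lemma 5.** *Almost surely, $\frac1T\int_0^T\delta_{h_{u_t}}\,dt\to\lambda$ weakly as $T\to\infty$.*

*Proof.* Put $\ell_i=-\log r_i$. We have $u_t=\omega|n$ on consecutive intervals of $t$ of lengths $\ell_{\omega_n}$. Apply (FJ1) and Birkhoff's theorem to $\ell_{\omega_1}\varphi(gh_{\omega_1})$, for $\varphi$ in a countable dense subset of $C(G)$ containing $1$. It follows that $gh_{u_t}$ equidistributes for almost every $(\omega,g)$. Now translate by $g^{-1}$. ∎

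Define
$$a_t(V)=\int_GH_t(\pi_Vg\nu)\,d\lambda(g).$$
Convergence of subspaces means convergence of their orthogonal projections.

**Lemma 6.** *The limit $\alpha(V)=\lim_{t\to\infty}a_t(V)/t$ exists, and the following hold.*

*(a) $a_t(V)\le t\alpha(V)+O(1)$, uniformly in $V$ and $t\ge0$.*

*(b) If $V_j\to V$, $t_j\to\infty$ and $g_j\in G$, then $\liminf_j H_{t_j}(\pi_{V_j}g_j\nu)/t_j\ge\alpha(V)$. In particular, $\liminf_j a_{t_j}(V_j)/t_j\ge\alpha(V)$.*

*(c) The function $\alpha$ is $G$-invariant and lower semicontinuous, and $\alpha(\{0\})=0$. Also*
$$0\le\alpha(V)-\alpha(U)\le\dim V-\dim U\quad\text{if }U\subset V,\tag{6}$$
$$\alpha(U+V)+\alpha(U\cap V)\le\alpha(U)+\alpha(V)\quad\text{for all }U,V.\tag{7}$$

*Proof.* Condition on $u_t$ and use concavity of $\Delta_{t+m,m}$. This gives a constant $C$ such that, for $t\ge0$ and integers $m\ge1$,
$$H_{t+m}(\pi_Vg\nu)-H_t(\pi_Vg\nu)\ge\mathbb E\,H_m(\pi_Vgh_{u_t}\nu)-C.\tag{8}$$
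Integrating in $g$ shows that the sequence $a_m(V)-C$ is superadditive. So the limit exists and equals $\sup_m(a_m(V)-C)/m$. This proves (a). It also proves lower semicontinuity, since each $a_m$ is continuous.

Invariance follows from $\pi_{gV}=g\pi_Vg^{-1}$. For (6), write $\pi_V=\pi_U+\pi_{V\cap U^\perp}$. For (7), note that $\pi_{U+V}x$ is a linear function of $(\pi_Ux,\pi_Vx)$, while $\pi_{U\cap V}x$ is a linear function of each of $\pi_Ux$ and $\pi_Vx$. Now use submodularity of Shannon entropy.

For (b), integrate (8) over $t\in[0,T-m]$ to get
$$H_T(\pi_Vg\nu)\ge\frac1m\int_0^{T-m}\big(\mathbb E\,H_m(\pi_Vgh_{u_t}\nu)-C\big)\,dt-O(1).$$
For fixed $m$, the functions $h\mapsto H_m(\pi_Vgh\nu)$, indexed by $(V,g)$, form a compact subset of $C(G)$. So by Lemma 5,
$$\frac{H_T(\pi_Vg\nu)}T\ge\frac{a_m(V)-C}m-o(1)\qquad(T\to\infty),$$
uniformly in $V$ and $g$. Use continuity of $a_m$, and then let $m\to\infty$. ∎

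**Lemma 7.** *Let $F:\mathbb R^d\to\mathbb R^k$ be $C^1$, and put $V_x=(\ker DF(x))^\perp$. For $\nu$-almost every $x$, the lower local dimension of $F\nu$ at $F(x)$ is at least $\alpha(V_x)$.*

*Proof.* Fix an integer $m\ge1$ and $s\in[0,m)$. The constants $C$, $C'$ and $O(1)$ below may depend on $F$, but not on $m$ or $s$. Put
$$t_j=s+jm,\qquad\mathcal F_j=\sigma(u_{t_j}),\qquad c_j=\lfloor2^{t_j}F(x_{t_j})\rfloor.$$
Let $q_j(c)=\mathbb P(c_{j+1}=c\mid\mathcal F_j)$ and $I_j=-\log q_j(c_{j+1})$. The $I_j$ are bounded in terms of $m$, because $u_{t_{j+1}}$ extends $u_{t_j}$ by $O(m)$ letters.

On $f_{u_{t_j}}K$, the map $F$ differs from its linearization at $X$ by $o(2^{-t_j})$. So for large $j$,
$$\mathbb E(I_j\mid\mathcal F_j)=H_{t_j+m}(Ff_{u_{t_j}}\nu)+O(1)=H_m\big(DF(X)h_{u_{t_j}}\nu\big)+O(1).$$

For any fixed sequence $(c_1',\dots,c_N')$, successive conditioning gives
$$\mathbb E\big[\mathbf 1_{\{c_1=c_1',\dots,c_N=c_N'\}}\,2^{I_0+\dots+I_{N-1}}\big]\le1.$$
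Suppose $F(X)$ lies in a given grid cube $Q$ of side $2^{-t_N}$. Then $(c_1,\dots,c_N)$ has at most $C^N$ possible values, and the ball $B_N=B(F(X),2^{-(N+1)m})$ lies in $3Q$. Summing over $Q$, we obtain
$$\mathbb E\big[F\nu(B_N)\,2^{I_0+\dots+I_{N-1}}\big]\le3^kC^N.$$
Apply Markov's inequality, the Borel–Cantelli lemma, and the strong law for bounded martingale differences. Almost surely, for all large $N$,
$$-\log F\nu(B_N)\ge\sum_{j<N}H_m\big(DF(X)h_{u_{s+jm}}\nu\big)-C'N.\tag{9}$$

By Fubini, almost surely the set of $s$ for which (9) fails has measure tending to $0$ as $N\to\infty$. The left side of (9) is nonnegative and independent of $s$, and the summands are bounded. Averaging over $s$ therefore gives
$$-\log F\nu(B_N)\ge\frac1m\int_0^{Nm}H_m\big(DF(X)h_{u_t}\nu\big)\,dt-C'N-o(N).$$
By Lemma 5, the lower local dimension at $F(X)$ is at least
$$\frac1m\int_GH_m(DF(X)g\nu)\,d\lambda(g)-\frac{C'}m.$$
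The map $DF(X)$ is $\pi_{V_X}$ followed by an injective linear map on $V_X$. So the integral is $a_m(V_X)+O_X(1)$. Let $m\to\infty$. ∎

## 4. Unsaturated subspaces

Call a subspace $U$ **unsaturated** if $\alpha(U')>\alpha(U)-1$ for every linear hyperplane $U'$ of $U$. The zero subspace is unsaturated.

For such $U$, the projection of the discrete approximation $x_n$ gains almost no entropy between the scales $2^{-n}$ and $2^{-2n}$. We need this along sequences of subspaces.

**Proposition 8.** *Let $U$ be unsaturated. Suppose $U_j\to U$ and $\alpha(U_j)\to\alpha(U)$, and let $n_j\to\infty$ be integers. Then*
$$\int_GH_{2n_j}\big(\pi_{U_j}g\,x_{n_j}\big)\,d\lambda(g)\le\alpha(U)\,n_j+o(n_j).$$

*Proof.* We may assume $U\ne\{0\}$. Write $\alpha=\alpha(U)$, $n=n_j$ and $P=\pi_{U_j}$. The symbol $o(\cdot)$ refers to $j\to\infty$ with all other parameters fixed. By Lemma 6(a) and (b),
$$a_n(U_j)=\alpha n+o(n),\qquad a_{2n}(U_j)=2\alpha n+o(n).\tag{10}$$

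By compactness and lower semicontinuity, there is $\eta>0$ such that $\alpha(U')\ge\alpha-1+4\eta$ for all hyperplanes $U'$ of $U$. For each $\varepsilon>0$, once $m$ and $j$ both exceed a threshold depending on $\varepsilon$, we have
$$H_m(Pg\nu)\ge(\alpha-\varepsilon)m,\qquad H_m(\pi_{U'}g\nu)\ge(\alpha-1+3\eta)m\tag{11}$$
for all $g\in G$ and all hyperplanes $U'$ of $U_j$. Otherwise there would be counterexamples with $m,j\to\infty$ and with $U'$ converging to a hyperplane of $U$, contradicting Lemma 6(b).

A *piece of ratio $r$* is the law of $rPgX+b$, for some $g\in G$ and $b\in\mathbb R^d$. By self-similarity, a piece $\mu$ of ratio at least $2^{m-s}$ is a convex combination of pieces of ratio $\asymp2^{m-s}$. Hence, by concavity and (11), for large $m$ and $j$,
$$\Delta_{s,m}(\mu)\ge(\alpha-2\varepsilon)m\quad\text{for every piece $\mu$ of ratio at least }2^{m-s}.\tag{12}$$

**Step 1. A piece with typical entropy differs from its translates.**

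Write $\mu+v$ for the translate of $\mu$ by $v$.

*Claim. Fix $A\ge1$. Let $m$ be large in terms of $A$, and let $j$ be large. Suppose $\mu$ is a piece of ratio at least $2^{m-s}$ with $\Delta_{s,m}(\mu)\le(\alpha+\eta)m$. Then for every $v\in U_j$ with $A^{-1}2^{-s}\le|v|\le A2^{-s}$,*
$$\operatorname{tv}_s(\mu,\mu+v)\ge\eta2^{-m}.$$

Let $T$ be uniform on $\{0,v,\dots,(2^m-1)v\}$, with law $\tau$, and put $U'=U_j\cap v^\perp$. Let $Y$ be independent of $T$, with law a piece of ratio $\asymp2^{m-s}$. Since $\pi_{U'}(Y+T)=\pi_{U'}Y$, the chain rule and (11) give
$$H_s(Y+T)\ge H_s(\pi_{U'}Y)+H\big(\lfloor2^s(Y+T)\rfloor\,\big|\,Y\big)-O(1)\ge(\alpha-1+3\eta)m+m-O_A(1).$$
Also $H_{s-m}(Y+T)=O_A(1)$. Decomposing $\mu$ into such pieces and using concavity, we get
$$\Delta_{s,m}(\mu*\tau)\ge(\alpha+3\eta)m-O_A(1).$$
Concavity also gives $H_{s-m}(\mu*\tau)\ge H_{s-m}(\mu)$. Therefore
$$H_s(\mu*\tau)-H_s(\mu)\ge2\eta m-O_A(1)\ge\eta m.$$
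By (4), the left side is at most $m2^m\operatorname{tv}_s(\mu,\mu+v)$. This proves the claim.

**Step 2. Excess entropy produces many close pairs of words.**

Choose an affine basis $y_0=0,y_1,\dots,y_{d'}\in K$ of the affine span of $K$, and put $D=d(d'+1)$. For $g\in G$ and a word $u$, let
$$z_g(u)=\big(Pgf_u(y_0),\dots,Pgf_u(y_{d'})\big)\in\mathbb R^D.$$
Let $\theta_g$ be the law of $z_g(u_n)$. Then
$$H_n(\theta_g)=H_n(Pg\nu)+O(1),\qquad H_{2n}(Pgx_n)\le H_{2n}(\theta_g)+O(1).$$
Suppose the proposition fails. By (10), there is $c>0$ such that, along a subsequence,
$$\int_G\big(H_{2n}(\theta_g)-H_n(\theta_g)\big)\,d\lambda(g)\ge cn.\tag{13}$$

Fix an integer $l\ge4(1+D)/c$. Given $g\in G$ and $s\in\{n+1,\dots,2n\}$, call two possible values $u,u'$ of $u_n$ *adjacent* if
$$2^{-s}\le|z_g(u)-z_g(u')|_\infty\le2^{l-s}.$$
Start with the law of $u_n$ and run through all pairs of words in a fixed order. For each adjacent pair, remove from both words the smaller of their two remaining masses, and match the two removed masses with each other. At the end, match the remaining mass of each word with itself.

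This defines a symmetric coupling $(u,u')$ of the law of $u_n$ with itself, measurably in $g$. Under it, either $u=u'$ or $u,u'$ are adjacent. No two words with positive remaining mass are adjacent.

Inside any cube of side $2^{l-s}$, the points $z_g(u)$ with positive remaining mass are therefore at mutual sup-distances less than $2^{-s}$. So they meet at most $2^D$ cubes of any grid of side $2^{-s}$. Conditioning on whether $u=u'$ costs at most one bit. Thus
$$\Delta_{s,l}(\theta_g)\le1+D+Dl\,\mathbb P(u\ne u'\mid g,s).$$

From now on $g$ is random with law $\lambda$, and $s$ is independent of $g$ and uniform on $\{n+1,\dots,2n\}$. Given $(g,s)$, draw $(u,u')$ from the coupling. By (2) and (13), $\mathbb E\,\Delta_{s,l}(\theta_g)\ge lc-o(1)$. Hence, for large $j$,
$$\mathbb P(u\ne u')\ge\frac c{2D}.\tag{14}$$

**Step 3. Close pairs give approximate translates.**

For an affine map $\psi:\mathbb R^d\to\mathbb R^d$, put $\|\psi\|=\max_i|\psi(y_i)|_\infty$. On $K$, both the supremum and the Lipschitz constant of $\psi$ are $O(\|\psi\|)$. Every ball centred at some $y_i$ has positive $\nu$-measure. So there are $c_0,L_0>0$, independent of $\psi$, such that
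$$\mathbb P\big(|\psi(x_L)|\ge\|\psi\|/2\big)\ge c_0\quad\text{for all }L\ge L_0.\tag{15}$$

Let $w$ be a copy of $u_L$ independent of $(g,s,u,u')$, where $L\ge L_0$ is chosen below. Define
$$\psi=Pgf_{u'}-Pgf_u,\qquad v=\psi(f_w(0))\in U_j,$$
$$\mu=Pgf_uf_w\nu,\qquad\mu'=Pgf_{u'}f_w\nu.$$
We always have $\|\psi\|\le2^{l-s}$, and $\|\psi\|\ge2^{-s}$ when $u\ne u'$. By (14) and (15),
$$\mathbb P\big(A^{-1}2^{-s}\le|v|\le A2^{-s}\big)\ge c_1:=\frac{cc_0}{2D}\tag{16}$$
for some $A=O(2^l)$. Neither $A$ nor $c_1$ depends on $L$.

Couple $\mu$ and $\mu'$ by using the same point of $K$. Then (3) gives, for every integer $M\ge1$,
$$\operatorname{tv}_s(\mu',\mu+v)=O(2^{l-L}),\qquad\operatorname{tv}_{s-M}(\mu,\mu')=O(2^{l-M}).$$

We now fix the remaining constants. Put $\varepsilon=\eta c_1/8$. Choose $m$ large enough for (12) and for the claim of Step 1, and put $\gamma=\eta2^{-m-1}$. Then choose $L$ and $M$ so large that always
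$$\operatorname{tv}_s(\mu',\mu+v)\le\gamma,\qquad\operatorname{tv}_{s-M}(\mu,\mu')\le\gamma^2/4.\tag{17}$$

**Step 4. The contradiction.**

Given $(g,s)$, the word $u$ has the law of $u_n$. So $g,s,u,w$ are independent, and $gh_uh_w$ has law $\lambda$. The measure $\mu$ is a piece of ratio $\asymp2^{-n-L}$. Hence
$$\mathbb E\big(H_{2n}(\mu)-H_n(\mu)\big)=a_n(U_j)+O(L).$$
The same statements hold for $u'$ and $\mu'$. By (2) and (10), for each fixed integer $q\ge1$, each of the three quantities
$$\mathbb E\,\Delta_{s,q}(\mu),\qquad\mathbb E\,\Delta_{s,q}(\mu'),\qquad\mathbb E\,\Delta_{s,q}(Pg\nu)\qquad\text{equals }q\alpha+o(1).\tag{18}$$

With probability $1-o(1)$, the ratio of $\mu$ is at least $2^{m-s}$, so that (12) applies. By (18) with $q=m$ and Markov's inequality,
$$\mathbb P\big(\Delta_{s,m}(\mu)>(\alpha+\eta)m\big)\le\frac{2\varepsilon}\eta+o(1)=\frac{c_1}4+o(1).$$
Together with (16), this shows that for large $j$ the claim of Step 1 applies to $\mu$ and $v$ with probability at least $c_1/2$. On that event $\operatorname{tv}_s(\mu,\mu+v)\ge2\gamma$, and so $\operatorname{tv}_s(\mu,\mu')\ge\gamma$ by (17).

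Put
$$\Gamma=\Delta_{s,M}\Big(\frac{\mu+\mu'}2\Big)-\frac{\Delta_{s,M}(\mu)+\Delta_{s,M}(\mu')}2.$$
By concavity, $\Gamma\ge0$ always. On the event above, (5) at scale $s$, (4) at scale $s-M$, and (17) give $\Gamma\ge\gamma^2/2-\gamma^2/4$. Thus $\mathbb E\,\Gamma\ge c_1\gamma^2/8$.

Given $(g,s)$, the mean of the random measure $(\mu+\mu')/2$ is $Pg\nu$. By concavity and (18) with $q=M$,
$$M\alpha+o(1)=\mathbb E\,\Delta_{s,M}(Pg\nu)\ge\mathbb E\,\Delta_{s,M}\Big(\frac{\mu+\mu'}2\Big)\ge M\alpha+\frac{c_1\gamma^2}8-o(1).$$
This is a contradiction. ∎

## 5. Proofs of Theorem 1 and Corollary 2

Call $W$ **critical** if it is unsaturated and $\alpha(W')>\alpha(W)$ for every $W'\supsetneq W$.

**Proposition 9.** *There are at most countably many critical subspaces, and each is $G^\circ$-invariant.*

*Proof.* We show that if $W$ is critical, then $(W,\alpha(W))$ is an isolated point of the graph of $\alpha$. This implies both assertions. A subset of a separable metric space has at most countably many isolated points. And $\alpha$ is constant on the connected orbit $G^\circ W$, so $W$ is isolated in that orbit, which must then be $\{W\}$.

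Suppose instead that $W_j\to W$, with $W_j\ne W$ and $\alpha(W_j)\to\alpha(W)$. Using the operator norm, put
$$\delta_j=\|\pi_{W_j}-\pi_W\|,\qquad B_j=\frac{\pi_{W_j}-\pi_W}{\delta_j},\qquad n=n_j=\lfloor-\log\delta_j\rfloor.$$
Pass to a subsequence along which $B_j\to B$. Then $B$ is symmetric and $\|B\|=1$.

The identity $\pi_{W_j}^2=\pi_{W_j}$ gives $B=\pi_WB+B\pi_W$ in the limit. Hence $\pi_WB\pi_W=0$, that is, $BW\subset W^\perp$. Also $B\pi_W\ne0$, since otherwise its transpose $\pi_WB$ would vanish too, and so would $B$. Choose a unit vector $e\in W$ with $Be\ne0$. Then
$$W_j':=W+\mathbb RB_je\ \longrightarrow\ W':=W+\mathbb RBe\supsetneq W.$$

Fix $g\in G$, and put $Y=\pi_Wgx_n$ and $Y'=\pi_{W_j}gx_n$. Since $|Y-Y'|=O(2^{-n})$, each of $\lfloor2^{2n}Y\rfloor$ and $\lfloor2^{2n}Y'\rfloor$ determines $\lfloor2^nY\rfloor$ up to $O(1)$ choices. By submodularity,
$$H_{2n}(Y,Y')\le H_{2n}(Y)+H_{2n}(Y')-H_n(Y)+O(1).$$

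On the other hand,
$$\langle gx_n,B_je\rangle=\delta_j^{-1}\langle Y'-Y,e\rangle.$$
So the pair $(Y,Y')$, known to precision $2^{-2n}$, determines both $\pi_WgX$ and $\langle gX,B_je\rangle$ to precision $O(2^{-n})$. It therefore determines $\pi_{W_j'}gX$ to precision $O(2^{-n})$. The constant is uniform in $g$ and in large $j$, because $B_je$ stays away from $W$. Thus
$$H_n(\pi_{W_j'}g\nu)\le H_{2n}(Y)+H_{2n}(Y')-H_n(\pi_Wg\nu)+O(1).$$

Integrate over $g$. Apply Proposition 8 to the sequence $W_j$ and to the constant sequence $W$. This gives
$$a_n(W_j')\le2\alpha(W)n-a_n(W)+o(n)=\alpha(W)n+o(n).$$
By Lemma 6(b), $\alpha(W')\le\alpha(W)$. This contradicts the criticality of $W$. ∎

**Lemma 10.** *For all subspaces $V$ and $W$,*
$$\alpha(V)\le\alpha(W)+\dim V-\dim(V\cap W).$$
*For each $V$, equality holds for some critical $W$.*

*Proof.* The inequality follows from (6), applied to $V\cap W\subset V$ and to $V\cap W\subset W$.

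Choose $U\subset V$ of least dimension such that $\alpha(V)=\alpha(U)+\dim V-\dim U$. By (6) and minimality, $U$ is unsaturated. Choose $W\supset U$ of greatest dimension such that $\alpha(W)=\alpha(U)$.

To see that $W$ is critical, it remains to check that it is unsaturated. Let $W_0$ be a hyperplane of $W$. If $U\subset W_0$, then $\alpha(W_0)=\alpha(W)$. Otherwise $U+W_0=W$, and $U\cap W_0$ is a hyperplane of $U$. Then (7) gives
$$\alpha(W)-\alpha(W_0)\le\alpha(U)-\alpha(U\cap W_0)<1.$$

Finally, since $U\subset V\cap W$,
$$\alpha(V)=\alpha(W)+\dim V-\dim U\ge\alpha(W)+\dim V-\dim(V\cap W).\qquad∎$$

**Proof of Theorem 1.** Let $\mathcal W$ consist of $\{0\}$, $\mathbb R^d$ and the critical subspaces. By Proposition 9 and Lemmas 6(c) and 10, it suffices to show that every $\pi_V\nu$ is exact dimensional of dimension $\alpha(V)$.

First let $W$ be $G^\circ$-invariant. For a compactly supported exact dimensional measure, $H_t/t$ tends to the dimension. So by bounded convergence, the number $\beta$ given by (FJ2) for $W$ is $\alpha(W)$. Since $\lambda(G^\circ)>0$, the conclusion of (FJ2) holds for some $g\in G^\circ$. For this $g$ we have $\pi_Wg\nu=g\pi_W\nu$. Hence $\pi_W\nu$ is exact dimensional of dimension $\alpha(W)$. In particular, it is carried by a $\sigma$-compact set $E_W\subset W$ of packing dimension $\alpha(W)$.

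Now let $V$ be arbitrary. By Lemma 7, the lower local dimension of $\pi_V\nu$ is at least $\alpha(V)$ almost everywhere. Take a critical $W$ giving equality in Lemma 10, and let $V'$ be the orthogonal complement of $V\cap W$ in $V$. Then
$$\pi_Vx=\pi_{V\cap W}(\pi_Wx)+\pi_{V'}x.$$
So $\pi_V\nu$ is carried by a Lipschitz image of $E_W\times V'$. This set has packing dimension at most $\alpha(W)+\dim V'=\alpha(V)$. Hence the upper local dimension of $\pi_V\nu$ is at most $\alpha(V)$ almost everywhere. ∎

**Proof of Corollary 2.** *Parts 1 and 2.* The terms $W=\{0\}$ and $W=\mathbb R^d$ in (1) equal $\dim V$ and $\dim\nu$. If $V\cap W=\{0\}$, the term for $W$ is at least $\dim V$. If $V+W=\mathbb R^d$, it equals $\alpha(W)+d-\dim W$, which is at least $\dim\nu$ by (6).

For the converses, recall that a compact Lie group is topologically finitely generated.

*Part 3.* Let $W$ be $G$-invariant and not transversal to $V$. Then
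$$\rho:=\dim\pi_V(W^\perp)=\dim V-\dim(V\cap W)<\min\{\dim V,\dim W^\perp\}.$$
For small $r$, let $\{b_i\}$ be a maximal $3r$-separated subset of $W^\perp\cap B(0,1/2)$. Choose $h_i\in G$ generating a dense subgroup. The maps $rh_ix+b_i$ are strongly separated. With equal weights, $\nu$ is supported in $W^\perp$, and $\dim\nu\to\dim W^\perp$ as $r\to0$. But $\dim\pi_V\nu\le\rho$.

*Part 4.* Let $W$ be a proper nonzero $G^\circ$-invariant subspace. Take $N$ maps $rh_ix+b_i$, with equal weights and distinct $b_i$, such that $h_1=h_2=I$, $b_1-b_2\in W^\perp$, and the $h_i$ generate a dense subgroup of $G$. For small $r$ they are strongly separated and $\dim\nu=\log N/\log(1/r)<1$.

Consider the positions $j\le n$ with $\omega_j\in\{1,2\}$ and $h_{\omega|(j-1)}\in G^\circ$. By Lemma 5, their expected number is at least $cn$ for some $c>0$ and all large $n$. Exchanging the letters 1 and 2 at any of these positions changes neither the set of such positions nor $\pi_Wf_{\omega|n}(0)$. So this random point has Shannon entropy at most $n(\log N-c)$. Therefore $\dim\pi_W\nu<\dim\nu=\min\{\dim W,\dim\nu\}$. ∎

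## 6. Analytic images

**Proof of Theorem 3.** We first recall why $\nu(M)=0$ for every embedded $C^1$ hypersurface $M$. If $\nu(M)>0$, martingale convergence gives $\omega$ with $X\in M$ and $\nu(f_{\omega|n}^{-1}M)\to1$. The sets $K\cap f_{\omega|n}^{-1}M$ lie within $o(1)$ of affine hyperplanes. A limit of these hyperplanes has full measure and so contains $K$, contrary to assumption.

The zero set of a nonzero analytic function $\varphi$ on $\Omega$ is covered by the countably many hypersurfaces $\{\partial^\beta\varphi=0,\ \nabla\partial^\beta\varphi\ne0\}$. So it is $\nu$-null.

Put $\rho(W)=\max_x\operatorname{rank}(DF(x)|_{W^\perp})$, and let $s_0=\inf_{W\in\mathcal W}\{\alpha(W)+\rho(W)\}$. The rank is smaller than $\rho(W)$ only on a subset of the zero set of a nonzero analytic minor. Since $\mathcal W$ is countable, $\nu$-almost every $x$ satisfies
$$\rho(W)=\operatorname{rank}(DF(x)|_{W^\perp})=\dim V_x-\dim(V_x\cap W)\quad\text{for all }W\in\mathcal W.$$
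For such $x$, Theorem 1 shows that $\alpha(V_x)=s_0$ and that the infimum defining $s_0$ is attained.

*Lower bound.* Let $E$ be Borel with $F\nu(E)>0$. Choose a closed ball $B\subset\Omega$ with $\nu(B\cap F^{-1}E)>0$, and a $C^1$ map $\tilde F$ on $\mathbb R^d$ that equals $F$ near $B$. By Lemma 7, $\tilde F\nu$ has lower local dimension at least $s_0$ on a subset of $E$ of positive $\tilde F\nu$-measure. So $\dim_HE\ge s_0$. As $E$ was arbitrary, the lower local dimension of $F\nu$ is at least $s_0$ almost everywhere.

*Upper bound.* Let $W$ attain the infimum. Near $\nu$-almost every point, the map $(\pi_W,F)$ has constant rank $\dim W+\rho(W)$. By the constant rank theorem, $F$ is locally a smooth function of $\pi_W$ and of $\rho(W)$ of its own coordinates. So $F\nu$ is carried by countably many Lipschitz images of subsets of $E_W\times\mathbb R^{\rho(W)}$. These have packing dimension at most $s_0$. Hence the upper local dimension of $F\nu$ is at most $s_0$ almost everywhere. ∎

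**Corollary 11.** *For every self-similar measure $\nu$ and every $a\in\mathbb R^d$, the image of $\nu$ under $x\mapsto|x-a|^2$ has dimension $\min\{1,\dim\nu\}$.*

*Proof.* Restrict to the affine span of $K$. The function is non-constant on every line, so $\rho(W)=1$ for every proper subspace $W$. Apply Theorem 3. ∎

## 7. Self-similar sets

**Lemma 12.** *For every $V$ and $\varepsilon>0$, there is a self-similar measure $\nu'$ supported in $K$, with rotation group $G^\circ$, such that $\dim\pi_V\nu'\ge\overline{\dim}_B\,\pi_VK-\varepsilon$.*

*Proof.* For each $c$ in the finite group $G/G^\circ$, choose words $v_c,w_c$ with $h_{v_c}\in c$ and $h_{w_c}\in c^{-1}$. Take both empty when $c$ is trivial. Appending a suitable $w_c$ extends any word to one whose orthogonal part lies in $G^\circ$.

By Schreier's lemma, the dense subgroup $\langle h_i\rangle\cap G^\circ$ of $G^\circ$ is generated by the elements
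$$h_{v_c}h_ih_{v_{c'}}^{-1}=h_{v_c\,i\,w_{c'}}\,h_{v_{c'}w_{c'}}^{-1},\qquad c'=ch_i.$$
So there is a finite set $R$ of words whose orthogonal parts generate a dense subgroup of $G^\circ$.

Take a $2^{-n}$-separated subset of $\pi_VK$ of largest cardinality $N$. For each of its points $y$, choose a word $u$ with
$$r_u\asymp2^{-n},\qquad h_u\in G^\circ,\qquad\pi_Vf_uK\subset B(y,O(2^{-n})).$$
For one of these words $u$, also add the words $uw$ with $w\in R$. Let $\nu'$ be the self-similar measure of the resulting list, with equal weights. Its rotation group is $G^\circ$.

Let $W$ be $G^\circ$-invariant, and put $\rho=\dim V-\dim(V\cap W)$. Each $f_u$ in the list induces a similarity of $W$ of ratio $r_u$, and $\pi_W\nu'$ is self-similar for these maps.

A ball of radius at most $2^{-n}$ meets $\pi_Wf_uK$ for only $O(2^{n\rho})$ members of the list. This is because, for the corresponding points $y$, the projections $\pi_{V\cap W}y$ lie in one ball of radius $O(2^{-n})$. So $\Phi(r)=\sup_z\pi_W\nu'(B(z,r))$ satisfies
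$$\Phi(r)\le C2^{n\rho}N^{-1}\,\Phi(C2^nr)\qquad(r\le2^{-n}),$$
with $C\ge1$ independent of $n$ and $W$. Iterating gives
$$\dim\pi_W\nu'\ge\frac{\log N-n\rho-\log C}{n+\log C}=\frac{\log N}n-\rho-O(1/n).$$
By Theorem 1, $\dim\pi_V\nu'\ge\frac1n\log N-O(1/n)$. Choose $n$ large along a sequence realizing the upper box dimension. ∎

**Proof of Theorem 4.** Part 1 follows from Lemma 12, since $\dim_H\pi_VK\ge\dim\pi_V\nu'$.

Taking $V=\mathbb R^d$ in Lemma 12 gives self-similar measures $\nu_j$ on $K$, with rotation group $G^\circ$, such that $\dim\nu_j\to\dim_HK$. Part 2 follows from Corollary 2(1), using the union of the families $\mathcal W$ of the $\nu_j$. Part 3 follows by applying Corollary 11 to the $\nu_j$, since the square root is locally bi-Lipschitz on $(0,\infty)$. ∎
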